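\documentclass{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sym}{Sym}
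\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Int}{int}

\title{Bending the harmonic representations of hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\tau_k:\SO_0(n,1)\to\SL(N,\R)$ be the representation on harmonic
polynomials of degree $k$. Its restriction to a closed hyperbolic
manifold group stays discrete and faithful under all deformations when
$n=2$ (Hitchin representations) and when $k=1$ (convex projective
structures). We study the remaining cases. We prove that if $n$ is
even, or if $n\ge 2k$, then every bending of $\tau_k$ along disjoint
totally geodesic hypersurfaces is projective Anosov, no matter how
large. We also prove that for $n=3$, $k\ge2$ and for $n=5$, $k\ge 6$,
bending can destroy both faithfulness and discreteness. In particular,
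in dimension three, the standard representation is the only irreducible
proximal representation whose deformations are always discrete and
faithful.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

A \emph{higher Teichm\"uller space} is a connected component of the
character variety of a surface group which consists of discrete and
faithful representations. In her ICM survey
\cite[\S14]{Wie}, Wienhard raised the problem of understanding such
components for closed manifolds of higher dimension. For a closed
hyperbolic $n$-manifold with fundamental group $\Gamma<\SO_0(n,1)$, the
basic examples come from two embeddings of $\SO_0(n,1)$. The first is
the inclusion into $\SL(n+1,\R)$, by work of Koszul \cite{Kos} and
Benoist \cite{Ben3}. The second is the inclusion into $\SO(n,q)$, by
work of Barbot \cite{Bar} for $q=2$ and of Beyrer--Kassel \cite{BK} in
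general.

Neither family contains the best known examples for surfaces, which
arise from irreducible representations of large dimension. These
representations do have counterparts for every $n$. Let
\[
  \tau_k:\SO_0(n,1)\to\SL(N,\R),\qquad
  N=\binom{n+k}{n}-\binom{n+k-2}{n},
\]
be the representation on harmonic polynomials of degree $k\ge1$. The
$\tau_k$ are exactly the nontrivial irreducible real representations of
$\SO_0(n,1)$ whose image contains a proximal element. So the following
is a natural case of Wienhard's problem.

\begin{question}\label{q:main}
For which $n$ and $k$ does the component of $\tau_k|_\Gamma$ in
$\Hom(\Gamma,\SL(N,\R))$ consist of discrete and faithful
representations, for every closed hyperbolic $n$-manifold group
$\Gamma$?
\end{question}

When $n=2$ this component is a Hitchin component, and the answer is yes
for all $k$, by Labourie \cite{Lab} and Fock--Goncharov \cite{FG}. When
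$k=1$ the answer is yes for all $n$, by the theorems of Koszul and
Benoist. In both cases the representations are even projective Anosov
(see \cite{Lab,Ben1,GW}). For $n\ge3$ and $k\ge2$ we know of no earlier
result on the question. Small deformations are Anosov because this is an
open condition, and Kannaka--Kobayashi \cite{KK} have described their
Zariski closures.

The main source of large deformations is the \emph{bending}
construction of Johnson--Millson \cite{JM}. If
$M=\Gamma\backslash\HH^n$ contains disjoint, embedded, co-oriented,
closed totally geodesic hypersurfaces $\Sigma_1,\dots,\Sigma_b$, then
$\tau_k|_\Gamma$ can be bent along each $\Sigma_i$ by an element of a
group $A\cong\R^k$. This gives a connected family of representations
$\rho_{\mathbf a}:\Gamma\to\SL(N,\R)$, for $\mathbf a\in A^b$, which we
call the \emph{bendings of $\tau_k$}. We recall the construction in
Section~\ref{sec:bending}. The aim of this paper is to show that the
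behavior of these families depends in an unexpected way on $n$.

\subsection{Results}

From now on we assume $n\ge3$.

\subsubsection{Even dimensions}

In even dimensions, bending behaves as it does in the Hitchin component.

\begin{theorem}\label{thm:even}
Suppose that $n$ is even, or that $n\ge2k$. Then for every closed
hyperbolic $n$-manifold and every family of hypersurfaces as above,
every bending of $\tau_k$ is projective Anosov. In particular it is
discrete and faithful.
\end{theorem}

There is no restriction on the bending parameters or on the distances
between the hypersurfaces, and we do not pass to a finite cover. The
resulting families are as large as the number of parameters suggests:

\begin{prop}\label{prop:locus}
For all $n\ge 3$ and $k,b\ge1$, the map
$\mathbf a\mapsto[\rho_{\mathbf a}]$ from $A^b\cong\R^{kb}$ to the
character variety is injective and proper. For $\mathbf a$ in a dense
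open set, $\rho_{\mathbf a}(\Gamma)$ is Zariski dense in $\SL(N,\R)$.
\end{prop}

In every dimension there are closed hyperbolic manifolds for which $b$
is arbitrarily large (see \cite{Mil,JM}, or Lemma~\ref{lem:cover}
below).

\subsubsection{Dimensions three and five}

In odd dimensions the answer to Question~\ref{q:main} can be negative.

\begin{theorem}\label{thm:odd}
Suppose that $n=3$ and $k\ge2$, or that $n=5$ and $k\ge6$. Then there is
a closed hyperbolic $n$-manifold for which one bending of $\tau_k$ is
not injective, and another has non-discrete image.
\end{theorem}

Together with Benoist's theorem, this settles Question~\ref{q:main} in
dimension three.

\begin{cor}
The component of $\tau_k|_\Gamma$ consists of discrete and faithful
representations for every closed hyperbolic $3$-manifold group $\Gamma$
if and only if $k=1$.
\end{cor}

\subsubsection{A dichotomy}

Both theorems come from one algebraic criterion. Harmonic polynomials on
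$n$-dimensional Minkowski space can be multiplied by a future-directed
vector, or differentiated along one. We call the pair $(n,k)$
\emph{positive} if no sequence of these operations, staying in degrees
at most $k$, turns the constant $1$ into a negative constant (see
Definition~\ref{def:positive}).

\begin{theorem}\label{thm:dichotomy}
Let $n\ge3$ and $k\ge1$.
\begin{enumerate}
\item If $(n,k)$ is positive, then every bending of $\tau_k$, for every
  closed hyperbolic $n$-manifold, is projective Anosov.
\item If $(n,k)$ is not positive, then there is a closed hyperbolic
  $n$-manifold for which one bending of $\tau_k$ is not injective, and
  another has non-discrete image.
\end{enumerate}
\end{theorem}

For surfaces, the analogous property is the nonnegativity of the
Chevalley generators which underlies total positivity, as used in
\cite{FG}. In even dimensions we prove positivity by writing harmonic
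polynomials as Hermitian forms in pure spinors.

\begin{remark}
We do not answer Question~\ref{q:main} completely. In even dimensions,
Theorem~\ref{thm:even} covers all bendings along disjoint hypersurfaces,
but the component may contain other representations, and we prove
nothing about those. We also do not know whether $(n,k)$ is positive
when $n=5$ and $3\le k\le5$, or when $n\ge7$ is odd and $2k>n$.
\end{remark}

\section{Harmonic tensors and bending: notation and background}
\label{sec:background}

In this section we set up the representations $\tau_k$ and their
bendings, and we compute how a translation perpendicular to a hyperplane
interacts with the bending group.

\subsection{Harmonic tensors}

Let $X$ be a time-oriented Lorentzian vector space of dimension
$m\ge3$, with signature $(+,-,\dots,-)$. A \emph{future vector} is an
element of the closed future cone. Any two future vectors have
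nonnegative inner product, and every future vector is a sum of null
future vectors.

For $u\in X$, let $\partial_u$ be the derivation of $\Sym X$ with
$\partial_uv=\ip uv$ for $v\in X$. If $(b_i)$ and $(b^i)$ are dual bases
of $X$, we put $q=q_X=\sum b_ib^i$ and
$\Delta=\sum\partial_{b_i}\partial_{b^i}$. We define
\[
  \cH_j(X)=\Sym^jX\,/\,q\Sym^{j-2}X .
\]
Every class has a unique representative in $\ker\Delta$, and we identify
the class with this representative. For $f\in\Sym^jX$ it is
\begin{equation}\label{eq:proj}
  [f]=\sum_{i\ge0}\frac{(-1)^i\,q^i\Delta^if}
  {\prod_{l=1}^i2l\,(m+2j-2-2l)} .
\end{equation}
The spaces $\cH_j(X)$ are pairwise non-isomorphic, absolutely
irreducible representations of $\SO_0(X)$. The formula
$(v_1\cdots v_j,f)=\partial_{v_1}\cdots\partial_{v_j}f$ defines an
invariant symmetric form on $\Sym^jX$. It satisfies
$(qf,f')=(f,\Delta f')$ and is nondegenerate on $\cH_j(X)$.

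For $u\in X$ we have the operators
\[
  \mu_u:\cH_j(X)\to\cH_{j+1}(X),\quad \mu_uh=[uh],
  \qquad\text{and}\qquad
  \partial_u:\cH_{j+1}(X)\to\cH_j(X).
\]

\subsection{Hyperplanes and blocks}

For the rest of the paper, $V$ is a Lorentzian space of dimension $n+1$,
$G=\SO_0(V)$ has Lie algebra $\g$, and $\HH^n$ is the set of unit future
vectors in $V$. We write $\cV=\cH_k(V)$, and $\tau=\tau_k$ for the
action of $G$ or $\g$ on $\cV$.

Fix $e\in V$ with $\ip ee=-1$. Let $U=e^\perp$, a Lorentzian space of
dimension $n$, and let $L=\SO_0(U)$ be the stabilizer of $e$ in $G$. Fix
a point $o$ in the hyperplane $\HH^n\cap U$. Since $q_V=q_U-e^2$, we
have
\[
  \cV=\Sym^kU\oplus e\Sym^{k-1}U=\bigoplus_{j=0}^k\cV_j,
  \qquad \cV_j=e^{k-j}\,\cH_j(U).
\]
We call the $\cV_j$ \emph{blocks}, and identify $\cV_j$ with $\cH_j(U)$.
They are the irreducible summands of $\cV$ under $L$, and so they are
mutually orthogonal. The \emph{bending group} $A\cong\R^k$ consists of
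the elements of $\SL(\cV)$ which act on each block by a positive scalar.
It commutes with $\tau(g)$ whenever $ge=\pm e$. So for $a\in A$ and any
hyperplane $W=g(\HH^n\cap U)$, the element
\[
  a[W]=\tau(g)\,a\,\tau(g)^{-1}
\]
depends only on $a$ and $W$.

For $u\in U$, define $B_u\in\g$ by $B_ue=u$ and $B_uv=\ip uve$ for
$v\in U$. These elements generate $\g$ as a Lie algebra, and
$\exp(tB_o)$ translates by $t$ along the geodesic through $o$
perpendicular to $\HH^n\cap U$.

\begin{lem}\label{lem:boost}
For $u\in U$ and $h\in\cH_j(U)$, we have
\[
  \tau(B_u)(e^{k-j}h)=(k-j)\,e^{k-j-1}\mu_uh
  +\Bigl(1+\frac{k-j}{n+2j-2}\Bigr)e^{k-j+1}\partial_uh .
\]
\end{lem}

\begin{proof}
As $B_u$ acts by a derivation, the left side is
$(k-j)e^{k-j-1}uh+e^{k-j+1}\partial_uh$. By \eqref{eq:proj} we have
$uh=\mu_uh+q_U\,\partial_uh/(n+2j-2)$, and $q_U=e^2$ modulo $q_V$.
\end{proof}

For a future vector $u\in U$ and $0\le j<k$, we may regard
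$\mu_u:\cV_j\to\cV_{j+1}$ or $\partial_u:\cV_{j+1}\to\cV_j$ as an
endomorphism of $\cV$ which vanishes on all the other blocks. We call
these endomorphisms \emph{elementary operators}. Each has square zero.

\begin{lem}\label{lem:elementary}
Every elementary operator is a limit of endomorphisms
$\Ad(a)\tau(B_u)$, with $a\in A$ and $u\in U$ a future vector.
\end{lem}

\begin{proof}
Let $a_s\in A$ be a multiple of the map which is $s$ on the blocks of
index greater than $j$, and $1$ on the others. By Lemma~\ref{lem:boost},
$\Ad(a_s)\tau(B_{u/s})$ tends to a positive multiple of
$\mu_u:\cV_j\to\cV_{j+1}$ as $s\to\infty$. Likewise
$\Ad(a_s)\tau(B_{su})$ tends to a positive multiple of
$\partial_u:\cV_{j+1}\to\cV_j$ as $s\to0$. Now rescale $u$.
\end{proof}

\begin{lem}\label{lem:generate}
For all $a$ in a dense open subset of $A$, the Lie algebra
$\mathfrak{sl}(\cV)$ is generated by $\tau(\g)$ and $\Ad(a)\tau(\g)$.
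\end{lem}

\begin{proof}
The elementary operator $\mu_o:\cV_0\to\cV_1$ has rank one. An
irreducible complex subalgebra of $\mathfrak{sl}(N,\C)$ containing an
element of rank one is either $\mathfrak{sl}(N,\C)$ or a symplectic
algebra \cite{GQS}. Since $\tau$ is absolutely irreducible and preserves
a symmetric form, it preserves no symplectic form. So $\tau(\g)$ and
$\mu_o$ generate $\mathfrak{sl}(\cV)$. Generating is a Zariski open
condition. By Lemma~\ref{lem:elementary} the conclusion therefore holds
for some $a$, and hence on a dense open set.
\end{proof}

\subsection{Bending}\label{sec:bending}

Let $\Gamma<G$ be a torsion-free cocompact lattice, and let
$\Sigma_1,\dots,\Sigma_b$ be disjoint, connected, embedded, co-oriented,
closed totally geodesic hypersurfaces in $\Gamma\backslash\HH^n$. Their
lifts to $\HH^n$ are called \emph{walls}, and the complementary
components are called \emph{chambers}. The dual graph is a tree, and the
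distance between distinct walls is bounded below.

Fix a chamber $\Omega_0$ and $\mathbf a=(a_1,\dots,a_b)\in A^b$. For a
chamber $\Omega$, let $W_1,\dots,W_r$ be the walls separating $\Omega_0$
from $\Omega$, in order, and put
\[
  \beta(\Omega)=b_1[W_1]\cdots b_r[W_r].
\]
Here $b_l=a_i$ if $W_l$ is a lift of $\Sigma_i$ which is crossed in the
direction of its co-orientation, and $b_l=a_i^{-1}$ if it is crossed in
the other direction. The \emph{bending} of $\tau$ with parameter
$\mathbf a$ is the representation
\[
  \rho_{\mathbf a}(\gamma)=\beta(\gamma\Omega_0)\,\tau(\gamma).
\]
If $\gamma$ stabilizes a chamber $\Omega$, for instance if it stabilizes
a wall bounding $\Omega$, then
\begin{equation}\label{eq:chamber}
  \rho_{\mathbf a}(\gamma)=\beta(\Omega)\,\tau(\gamma)\,\beta(\Omega)^{-1}.
\end{equation}

We will use the following order on co-oriented hyperplanes. Let
\[
  G^+=\{m\exp(tB_o)\,m' : t>0,\ m,m'\in L\}.
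\]
This is an open subset of $G$ whose closure contains $L$. For $g,g'\in G$
we write $ge\prec g'e$ if $g^{-1}g'\in G^+$. Geometrically, this says
that the hyperplanes with unit normals $ge$ and $g'e$ are at positive
distance $t$, and that both normals point along the common perpendicular
in the direction from the first hyperplane to the second.

\subsection{Anosov representations}

Choose an inner product on $\cV$ which is invariant under the stabilizer
of $o$, and for which $\tau(B_o)$ is symmetric. For $T\in\GL(\cV)$ with
singular values $\sigma_1\ge\sigma_2\ge\cdots$, let
\[
  \kappa(T)=\log(\sigma_1/\sigma_2)=2\log\|T\|-\log\|\Lambda^2T\|.
\]
Then $\kappa(\tau(g))=d(o,go)$ for $g\in G$. By work of
Kapovich--Leeb--Porti \cite{KLP} and Bochi--Potrie--Sambarino
\cite{BPS}, a representation $\rho:\Gamma\to\SL(\cV)$ is
\emph{projective Anosov} if and only if there is $D>0$ with
\begin{equation}\label{eq:anosov}
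  d(o,\gamma o)\le D\bigl(\kappa(\rho(\gamma))+1\bigr)
  \qquad\text{for all }\gamma\in\Gamma .
\end{equation}

\subsection{The bending locus}

We can now check that different bendings really are different.

\begin{proof}[Proof of Proposition~\ref{prop:locus}]
A chamber lies within bounded distance of its boundary, so it has at
least two boundary walls. By the Borel density theorem, the Zariski
closure of its stabilizer contains two distinct conjugates of $L$. The
Lie algebra of $L$ is maximal in $\g$, so this Zariski closure contains
$G$.

Let $\Omega,\Omega'$ be the two chambers adjacent along a lift $W$ of
$\Sigma_i$, and write $a=a_i[W]$. By \eqref{eq:chamber}, after a
conjugation $\rho_{\mathbf a}$ agrees with $\tau$ on the stabilizer of
one chamber, say $\Omega$, and with $a\tau a^{-1}$ on the stabilizer of
$\Omega'$. Zariski density for generic $a_i$ now follows from
Lemma~\ref{lem:generate}. Moreover, if $\gamma$ stabilizes $\Omega$ and
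$\gamma'$ stabilizes $\Omega'$, then
\[
  \tr\rho_{\mathbf a}(\gamma\gamma')
  =\tr\bigl(\tau(\gamma)\,a\,\tau(\gamma')\,a^{-1}\bigr).
\]
By Burnside's theorem the $\tau(\gamma)$ span $\End(\cV)$, and so do the
$\tau(\gamma')$. Hence the action of $a$ on $\End(\cV)$ by conjugation
is a linear function of finitely many of these traces. This action
depends injectively and properly on $a_i\in A$.
\end{proof}

\section{Positive pairs}\label{sec:positive}

The goal of this section is to decide positivity for the pairs $(n,k)$
in Theorems~\ref{thm:even} and~\ref{thm:odd}. Everything here takes
place in the $n$-dimensional space $U$, and we abbreviate $\cH_j(U)$ to
$\cH_j$ and $q_U$ to $q$.

\subsection{Words and cones}

\begin{definition}\label{def:positive}
A \emph{word of height at most $k$} is a composition of operators
$\mu_u$ and $\partial_u$, with each $u$ a future vector, which starts at
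$\cH_0=\R$ and passes only through the spaces $\cH_0,\dots,\cH_k$. The
word is \emph{closed} if it ends at $\cH_0$, and its \emph{value} is
then the image of $1$. The pair $(n,k)$ is \emph{positive} if every
closed word of height at most $k$ has nonnegative value.
\end{definition}

The pair $(n,1)$ is always positive, since the values in question are
products of inner products of future vectors.

\begin{lem}\label{lem:cones}
The pair $(n,k)$ is positive if and only if there are convex cones
$C_j\subset\cH_j$, for $0\le j\le k$, such that $C_0=\R_{\ge0}$ and
\begin{equation}\label{eq:updown}
  \mu_uC_j\subset C_{j+1},\qquad\partial_uC_{j+1}\subset C_j
\end{equation}
for all future $u$ and all $0\le j<k$. In that case the $C_j$ can be
chosen to be closed, to be $L$-invariant, and to contain no line.
\end{lem}

\begin{proof}
The existence of the cones clearly implies positivity. Conversely,
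suppose $(n,k)$ is positive. Let $C_j$ be the closed convex cone
generated by the images of $1$ under all words of height at most $k$
ending at $\cH_j$. These cones are $L$-invariant and satisfy
\eqref{eq:updown}, and $C_0=\R_{\ge0}$. The functional $\partial_o^j$ on
$\cH_j$ is nonzero, and it is nonnegative on $C_j$. So $C_j\cap-C_j$ is
a proper invariant subspace, which must vanish.
\end{proof}

\subsection{Large dimensions}

\begin{prop}\label{prop:large}
If $n\ge2k$, then $(n,k)$ is positive.
\end{prop}

\begin{proof}
Let $C_j$ be the convex cone generated by the classes of products of $j$
future vectors. We only need to check that
$\partial_uC_j\subset C_{j-1}$ for $2\le j\le k$. Let $f=v_1\cdots v_j$,
and let $f_{il}$ be the product with $v_i$ and $v_l$ omitted. By
\eqref{eq:proj}, we have modulo $q$
\[
  \partial_u[f]\equiv\partial_uf-\frac{u\,\Delta f}{n+2j-4}
  =\frac1{j-1}\sum_{i<l}y_{il}\,f_{il},
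\]
where
\[
  y_{il}=\ip u{v_i}v_l+\ip u{v_l}v_i-c\,\ip{v_i}{v_l}u,
  \qquad c=\frac{2(j-1)}{n+2j-4}.
\]
It suffices to show that $y_{il}$ is a future vector. By multilinearity
and continuity, we may assume that $u,v_i,v_l$ are null and pairwise
non-proportional. Then
\[
  \ip{y_{il}}{y_{il}}=2(1-2c)\ip u{v_i}\ip u{v_l}\ip{v_i}{v_l},
  \qquad \ip{y_{il}}u=2\ip u{v_i}\ip u{v_l}>0 .
\]
Since $n\ge2j$, we have $c\le1/2$, and we are done.
\end{proof}

\subsection{Even dimensions}

\begin{prop}\label{prop:evenpos}
If $n\ge4$ is even, then $(n,k)$ is positive for every $k$.
\end{prop}

\subsubsection{Example: dimension four}

We first describe the cones when $n=4$. Here $U$ is the space of
$2\times2$ Hermitian matrices, and the future vectors are the positive
semidefinite ones. The space $\cH_j$ is the space of Hermitian elements
of $\Sym^j\C^2\otimes\overline{\Sym^j\C^2}$, and we take $C_j$ to be the
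positive semidefinite cone. The operator $\mu_u$ is induced by
multiplication of polynomials, and $\partial_u$ is a partial trace. Both
preserve positive semidefiniteness.

In general we replace $\C^2$ with a half-spin representation, and
$\Sym^j\C^2$ with its $j$th Cartan power. The key point is the classical
fact that, in even dimension, a pure spinor determines a null vector.
This appears below as the identity $\sigma(q)=0$.

\subsubsection{Hermitian forms in pure spinors}

Write $n=2m$. All equivariance statements in this subsection refer to
the spin cover of $L$. Fix non-proportional null future vectors
$x,x^-\in U$, and let $Y=\{x,x^-\}^\perp\subset U$. Let $H$ be the
element of the Lie algebra of $L$ which acts by $1$, $0$, $-1$ on $x$,
$Y$, $x^-$ respectively. Let $K=\mathrm{Spin}(Y)$, a compact connected
group commuting with $H$. Take the Cartan subalgebra spanned by $H$ and
a maximal torus of $K$, with the standard coordinates
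$\varepsilon_1,\dots,\varepsilon_m$ of type $D_m$. Here
$\varepsilon_1$ is real and dual to $H$, while
$\varepsilon_2,\dots,\varepsilon_m$ are imaginary.

Let $S_j$ be the irreducible complex representation with highest weight
$\frac j2(\varepsilon_1+\dots+\varepsilon_m)$. The Cartan product makes
$\bigoplus_jS_j$ a commutative graded algebra. If $s$ is a highest
weight vector of $S_1$, then $s^j$ is a highest weight vector of $S_j$.
Let $Q_j\subset S_j\otimes\overline{S_j}$ be the real span of the
elements $z\otimes\bar z$, and let $Q_j^+$ be the cone of their sums.
Then $Q=\bigoplus_jQ_j$ is a commutative real algebra, and
$Q_i^+Q_j^+\subset Q_{i+j}^+$.

The largest eigenvalue of $H$ on $S_j$ is $j/2$. Its eigenspace is an
irreducible module for the centralizer of $H$, and so is irreducible
under $K$. By Schur's lemma we obtain:
\begin{itemize}
\item[$(*)$] The largest eigenvalue of $H$ on $Q_j$ is $j$. The
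  $K$-invariant vectors in its eigenspace form a line, spanned by a
  nonzero element of $Q_j^+$.
\end{itemize}

Let $\omega\in Q_1^+$ span this line for $j=1$. We can take
$\omega=\sum s_i\otimes\bar s_i$, where $(s_i)$ is a basis of the top
eigenspace which is orthonormal for a $K$-invariant form and has
$s_1=s$. Then $\omega^j$ is a sum of terms $z\otimes\bar z$, one of
which has $z=s^j$. So $\omega^j\ne0$, and it spans the line in $(*)$ for
$Q_j$.

The vector $\omega$ is a highest weight vector of weight
$\varepsilon_1$. Hence there is an equivariant linear map
$\sigma:U\to Q_1$ with $\sigma(x)=\omega$. Since $L$ is transitive on
nonzero null future vectors, $\sigma$ takes all future vectors into
$Q_1^+$. We extend $\sigma$ to an algebra homomorphism $\Sym U\to Q$.

\begin{lem}\label{lem:null}
We have $\sigma(q)=0$. Consequently $\sigma$ induces equivariant maps
$\cH_j\to Q_j$ satisfying $\sigma(\mu_uh)=\sigma(u)\sigma(h)$.
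\end{lem}

\begin{proof}
The element $\sigma(q)$ is an invariant in $S_2\otimes\overline{S_2}$.
If it were nonzero, $S_2$ would be isomorphic to the dual of
$\overline{S_2}$. That dual has the weight
$-\varepsilon_1+\varepsilon_2+\dots+\varepsilon_m$. This has the same
length as the highest weight of $S_2$, but is not in its orbit under the
Weyl group of type $D_m$. So it is not a weight of $S_2$.
\end{proof}

The construction of $\sigma$ applies equally well to the dual $S_1^*$.
It gives a nonzero equivariant linear map
$\sigma':U\to S_1^*\otimes\overline{S_1^*}$ which takes future vectors
to sums of elements $\xi\otimes\bar\xi$. For $j\ge1$, fix an equivariant
injection $S_j\to S_1\otimes S_{j-1}$. Each $\xi\in S_1^*$ then defines
a contraction $\iota_\xi:S_j\to S_{j-1}$. For $u\in U$, let
$D_u:Q_j\to Q_{j-1}$ be the contraction with $\sigma'(u)$. Explicitly,
if $\sigma'(u)=\sum\xi_i\otimes\bar\xi_i$, then
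\[
  D_u(z\otimes\bar z)=\sum_i\iota_{\xi_i}z\otimes\overline{\iota_{\xi_i}z}.
\]
So $D_uQ_j^+\subset Q_{j-1}^+$ whenever $u$ is a future vector.

\begin{lem}\label{lem:trace}
For each $j\ge1$ there is $c_j>0$ such that
$D_u\sigma(h)=c_j\,\sigma(\partial_uh)$ for all $u\in U$ and
$h\in\cH_j$.
\end{lem}

\begin{proof}
Both sides are bilinear and equivariant in $(u,h)$, and the $L$-orbit of
$x^j$ spans $\cH_j$. So we may assume $h=x^j$. We have
$\sigma(h)=\omega^j$ and $\sigma(\partial_uh)=j\ip ux\omega^{j-1}$.

If $u=x$ or $u\in Y$, then $D_u\omega^j$ lies in an eigenspace of $H$
with eigenvalue at least $j$. By $(*)$ for $Q_{j-1}$ it vanishes, as
does $\ip ux$. If $u=x^-$, then $D_u\omega^j$ is a $K$-invariant element
of $Q^+_{j-1}$ with eigenvalue $j-1$. By $(*)$ it is a nonnegative
multiple of $\omega^{j-1}$. This proves the identity for some
$c_j\ge0$.

Suppose that $c_j=0$. Then $D_u\omega^j=0$ for every future $u$. As
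$D_u\omega^j$ is a sum of terms $z\otimes\bar z$, each term vanishes. So
$\iota_\xi s^j=0$ for every $\xi$ occurring in an expression
$\sigma'(u)=\sum\xi_i\otimes\bar\xi_i$ with $u$ future. These $\xi$ span
a nonzero invariant subspace of $S_1^*$, which must be all of $S_1^*$.
This contradicts the injectivity of $S_j\to S_1\otimes S_{j-1}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:evenpos}]
Let $C_j=\{h\in\cH_j:\sigma(h)\in Q_j^+\}$. Then $C_0=\R_{\ge0}$, and
\eqref{eq:updown} holds by Lemmas~\ref{lem:null} and~\ref{lem:trace}.
\end{proof}

\subsection{Words with negative value}

\begin{prop}\label{prop:negative}
The pair $(n,k)$ is not positive if $n=3$ and $k\ge2$, or if $n=5$ and
$k\ge6$.
\end{prop}

\begin{proof}
Let $f$ and $f'$ each be a product of $j$ future vectors. Multiplying by
the factors of $f$, and then differentiating along the factors of $f'$,
gives a closed word of height $j$. By \eqref{eq:proj}, its value is
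\begin{equation}\label{eq:value}
  ([f],[f'])=\sum_{i\ge0}\frac{(-1)^i\,(\Delta^if,\Delta^if')}
  {\prod_{l=1}^i2l\,(n+2j-2-2l)} .
\end{equation}
In both examples, the factors of $f$ and $f'$ lie on two linked spheres
in the projectivized null cone.

For $n=3$, extend $o$ to an orthonormal basis $o,z,w$ of $U$. Take
$f=(o+z)(o-z)$ and $f'=(o+w)(o-w)$. Then $(f,f')=2$ and
$\Delta f=\Delta f'=4$. The value is $2-16/6=-2/3$.

For $n=5$, take an orthonormal basis $o,z_1,z_2,w_1,w_2$, and write
$|z|^2=z_1^2+z_2^2$ and $|w|^2=w_1^2+w_2^2$. Thus $q=o^2-|z|^2-|w|^2$.
Let
\begin{align*}
  f&=\prod_{l=0}^5\bigl(o+\cos(\tfrac{l\pi}3)z_1+\sin(\tfrac{l\pi}3)z_2\bigr)\\
  &=o^6-\tfrac32o^4|z|^2+\tfrac9{16}o^2|z|^4-\tfrac1{32}|z|^6
  -\tfrac1{32}\operatorname{Re}(z_1+iz_2)^6,
\end{align*}
and let $f'$ be the same product with $w$ in place of $z$. Modulo $q$ we
have $32f\equiv F(w)-\operatorname{Re}(z_1+iz_2)^6$, where
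\[
  F(w)=o^6+15\,o^4|w|^2+15\,o^2|w|^4+|w|^6 .
\]
The same holds for $f'$ with $z$ and $w$ exchanged. Averaging over
rotations of the $z$-plane and the $w$-plane shows that the terms
$\operatorname{Re}(\cdot)^6$ do not contribute to $([f],[f'])$. We
compute
\[
  \Delta F=-30\,o^4-60\,o^2|w|^2-6|w|^4,\qquad
  \Delta^2F=-120\,o^2-24|w|^2,\qquad \Delta^3F=-144 .
\]
Only the pure powers of $o$ contribute to
$(\Delta^iF(w),\Delta^iF(z))$, and $(o^j,o^j)=j!$. So \eqref{eq:value}
gives
\[
  32^2\,([f],[f'])=6!-\frac{30^2\cdot4!}{26}+\frac{120^2\cdot2!}{26\cdot44}
  -\frac{144^2}{26\cdot44\cdot54}=-\frac{12288}{143}<0 .\qedhere
\]
\end{proof}

\section{Bending for positive pairs}\label{sec:anosov}

In this section we prove part (1) of Theorem~\ref{thm:dichotomy}. By
Propositions~\ref{prop:large} and~\ref{prop:evenpos}, this will also
prove Theorem~\ref{thm:even}.

\subsection{Proof strategy}

We attach to each co-oriented hyperplane a convex cone in $\cV$. The
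cone is a direct sum of cones in the blocks, so every bending along the
hyperplane preserves it. Positivity implies that nested hyperplanes have
strictly nested cones. As in the cone criteria of \cite{BG,BPS}, each
wall crossed then contributes a definite amount to $\kappa$. A geodesic
can also travel a long way without crossing walls. We handle this with a
second estimate, which shows that the contributions of the stretches
between walls add up.

\subsection{An invariant cone}

Assume that $(n,k)$ is positive. Take closed $L$-invariant cones $C_j$
containing no line, as in Lemma~\ref{lem:cones}, and put
\[
  C=\bigoplus_{j=0}^ke^{k-j}C_j\subset\cV .
\]
This is a nonzero closed convex cone containing no line, and it is
preserved by $A$ and by $\tau(L)$.

\begin{lem}\label{lem:strict}
For every $t>0$, the map $\tau(\exp tB_o)$ takes $C\setminus\{0\}$ into
the interior of $C$.
\end{lem}

\begin{proof}
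By Lemma~\ref{lem:boost} and \eqref{eq:updown}, we have
$\tau(B_u)C\subset C$ for every future $u\in U$. Let
$v\in C\setminus\{0\}$, and let $\varphi$ be a nonzero functional which
is nonnegative on $C$. We must show that
$\varphi(\tau(\exp tB_o)v)>0$.

If not, then $\varphi(\tau(B_o)^pv)=0$ for all $p\ge0$. Given future
vectors $u_1,\dots,u_p$, each $o-\epsilon u_i$ is future for small
$\epsilon>0$. Substitute $B_o=B_{o-\epsilon u_i}+\epsilon B_{u_i}$ in
the $i$th factor and expand. All the terms are nonnegative, so
\[
  \varphi\bigl(\tau(B_{u_1})\cdots\tau(B_{u_p})v\bigr)=0 .
\]
The $B_u$ with $u$ future generate $\g$, and $\cV$ is irreducible. Hence
$\varphi=0$, a contradiction.
\end{proof}

\subsection{Products of positive maps}

The next lemma does not assume any bound on the maps $T_l$.

\begin{lem}\label{lem:products}
Let $E\in\GL(\cV)$ take $C\setminus\{0\}$ into $\Int C$. There are
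$\lambda,D>0$ with the following property. If $r\ge1$ and
$T_0,\dots,T_r\in\GL(\cV)$ take $C$ into itself, then
$T=T_0ET_1\cdots ET_r$ satisfies
\[
  \kappa(T)\ge\lambda r-D
  \qquad\text{and}\qquad
  \kappa(T)\ge\sum_{l=0}^r\kappa(T_l)-D(r+1).
\]
\end{lem}

\begin{proof}
We use Hilbert's projective metric on $\Int C$. The set
$E(C\setminus\{0\})$ has finite diameter. By Birkhoff's theorem
\cite{Bir}, $E$ contracts the metric by some factor $\theta<1$, and the
$T_l$ do not expand it. So $T(C\setminus\{0\})$ has diameter
$O(\theta^r)$. The angle between two vectors in $\Int C$ is at most a
constant times their Hilbert distance. If $(v_i)$ is a fixed basis of
$\cV$ contained in $C$, we conclude that
$\|Tv_i\wedge Tv_{i'}\|=O(\theta^r)\|T\|^2$. This gives the first
inequality.

For the second, fix $v_0\in\Int C$ and a functional $\varphi$ which is
positive on $C\setminus\{0\}$. There is $\epsilon>0$ such that
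$v_0\pm\epsilon v\in C$ for all unit vectors $v$. It follows that
$\varphi(T'v_0)$ is comparable to $\|T'\|$, uniformly over all linear
maps $T'$ taking $C$ into itself. By compactness there is also $\eta>0$
such that $Ev-\eta\varphi(v)v_0\in C$ for all $v\in C$. Applying this
$r$ times gives
\[
  \varphi(Tv_0)\ge\eta^r\prod_l\varphi(T_lv_0).
\]
So $\log\|T\|\ge\sum\log\|T_l\|-O(r+1)$. On the other hand
$\log\|\Lambda^2T\|\le\sum\log\|\Lambda^2T_l\|+O(r)$, and the inequality
follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}\,(1)]
Fix a bending $\rho=\rho_{\mathbf a}$. After conjugating $\Gamma$, we may
assume that $W_0=\HH^n\cap U$ is a wall bounding $\Omega_0$. Let
$\delta>0$ be a lower bound for the distance between distinct walls, and
let $E=\tau(\exp\delta B_o)$. Choose $\nu\in G$ with $\nu o=o$ and
$\nu e=-e$.

Let $\gamma\in\Gamma$. If $\gamma W_0=W_0$, then
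$\rho(\gamma)=\tau(\gamma)$ and $\kappa(\rho(\gamma))=d(o,\gamma o)$.
Otherwise, let $W_1,\dots,W_{r-1}$ be the walls separating $W_0$ from
$W_r=\gamma W_0$, in order. Choose unit normals
$e_0\prec e_1\prec\dots\prec e_r$ to $W_0,\dots,W_r$. Write $e_l=g_le$,
where $g_0\in\{1,\nu\}$ and $g_r\in\{\gamma,\gamma\nu\}$.

The walls separating $\Omega_0$ from $\gamma\Omega_0$ are
$W_1,\dots,W_{r-1}$, possibly together with $W_0$ and $W_r$. So there
are elements $b_l$ in the finite set $\{1,a_1^{\pm1},\dots,a_b^{\pm1}\}$
such that
\[
  \rho(\gamma)=\tau(g_0)\,b_0\,\tau(g_0^{-1}g_1)\,b_1\cdots
  \tau(g_{r-1}^{-1}g_r)\,b_r\,\tau(g_r^{-1}\gamma).
\]
The two outer factors are orthogonal, so they do not affect $\kappa$.
Write $g_{l-1}^{-1}g_l=m_l\exp(t_lB_o)m_l'$, with $m_l,m_l'\in L$ and
$t_l\ge\delta$. Put $m_{r+1}=1$ and
\[
  f_0=m_1,\qquad f_l=\exp\bigl((t_l-\delta)B_o\bigr)m_l'm_{l+1}
  \quad(1\le l\le r).
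\]
Since $A$ commutes with $\tau(L)$, we get
\[
  \kappa(\rho(\gamma))=\kappa(T_0ET_1\cdots ET_r),\qquad T_l=\tau(f_l)\,b_l .
\]
Each $T_l$ takes $C$ into itself, and $\kappa(T_l)\ge d(o,f_lo)-O(1)$.
Also
\[
  g_0^{-1}g_r=f_0\exp(\delta B_o)f_1\cdots\exp(\delta B_o)f_r,
\]
so $d(o,\gamma o)\le r\delta+\sum_ld(o,f_lo)$. Lemmas~\ref{lem:strict}
and~\ref{lem:products} now give
\[
  d(o,\gamma o)\le\kappa(\rho(\gamma))+O(r+1)
  \qquad\text{and}\qquad
  \lambda r\le\kappa(\rho(\gamma))+O(1),
\]
with constants independent of $\gamma$. Together these imply
\eqref{eq:anosov}.
\end{proof}

\section{Bending for non-positive pairs}\label{sec:nonpositive}

Our last goal is part (2) of Theorem~\ref{thm:dichotomy}. By
Proposition~\ref{prop:negative}, this will also prove
Theorem~\ref{thm:odd}. Throughout the section we assume that $(n,k)$ is
not positive, so in particular $k\ge2$.

We first show that bending along nested hyperplanes can produce every
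element of $\SL(\cV)$. We then realize a suitable chain of hyperplanes
in an arithmetic manifold, and bend the last wall of the chain back onto
the first.

\subsection{The bending semigroup}

Let $\cS\subset\SL(\cV)$ be the set of all products
\begin{equation}\label{eq:word}
  \tau(h_0)\,a_1\,\tau(h_1)\cdots a_r\,\tau(h_r),
  \qquad r\ge0,\quad h_i\in G^+,\quad a_i\in A .
\end{equation}
This is a semigroup: we concatenate two products by inserting $1\in A$
between them. Its closure $\overline{\cS}$ contains $A$, $\tau(L)$, and
$\tau(\exp B_u)$ for all future $u$. By Lemma~\ref{lem:elementary}, it
also contains $1+tX$ for every elementary operator $X$ and every
$t\ge0$.

By Lemma~\ref{lem:generate}, the groups $\tau(G)$ and $A$ generate
$\SL(\cV)$. By Sard's theorem, for some $r$ the product
\eqref{eq:word} has a regular point as a map on $G\times(A\times G)^r$.
This map is analytic, so its regular points are dense. Since $G^+$ is
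open, $\cS$ has nonempty interior.

We will use the following result from the theory of semigroups in Lie
groups. The set $\mathcal C$ is the invariant control set in a
Grassmannian determined by the parabolic type of the semigroup.

\begin{fact}[{San Martin--Tonelli \cite{ST}; see also \cite{SM}}]
\label{fact:ST}
Let $S\ne\SL(N,\R)$ be a subsemigroup of $\SL(N,\R)$ with nonempty
interior. Then $\Int S$ contains elements with $N$ distinct positive
eigenvalues. Moreover, there are $1\le d\le N-1$ and a closed
$S$-invariant set $\mathcal C$ of $d$-planes such that, for every such
element, the attracting $d$-plane lies in $\mathcal C$ and the repelling
$(N-d)$-plane is transverse to every plane in $\mathcal C$.
\end{fact}

\begin{prop}\label{prop:everything}
We have $\cS=\SL(\cV)$.
\end{prop}

\begin{proof}
Suppose not. The attracting planes of the elements in Fact~\ref{fact:ST}
form an open set, and so do their repelling planes. So there are
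nonempty open sets of $d$-planes $\Pi$ and $(N-d)$-planes $\Xi$ such
that $s\Pi$ is transverse to $\Xi$ for every $s\in\overline{\cS}$.

Let $s^*$ denote the adjoint of $s$ for the invariant symmetric form on
$\cV$. The automorphism $s\mapsto(s^*)^{-1}$ fixes $\tau(G)$ pointwise
and preserves $A$, so it preserves $\cS$. Passing to orthogonal
complements if necessary, we may therefore assume $d\le N/2$. In
Pl\"ucker coordinates, we have
\begin{equation}\label{eq:nonzero}
  p^*\bigl((\Lambda^ds)\,p\bigr)\ne0\qquad\text{for all }s\in\overline{\cS},
\end{equation}
where $p$ ranges over a spanning subset of $\Lambda^d\cV$ and $p^*$
ranges over a spanning subset of its dual.

Let $T\in\overline{\cS}$ be diagonalizable with positive eigenvalues,
and let $\pi$ be the spectral projection onto the top eigenspace of
$\Lambda^dT$. Choose $p,p^*$ with $p^*(\pi p)\ne0$. Suppose that $s(t)$,
$t\ge0$, is a path in $\overline{\cS}$ with $s(0)=1$, and that
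\[
  \pi\,(\Lambda^ds(t))\,\pi=\chi(t)\,\pi
\]
for a real function $\chi$. By \eqref{eq:nonzero}, for each $i\ge0$ the
function $t\mapsto p^*(\Lambda^d(T^is(t)T^i)\,p)$ has constant sign.
Normalizing and letting $i\to\infty$, we see that $\chi(t)\ge0$ for all
$t$. We will find $T$ and $s(t)$ for which this fails.

\emph{Case $d=1$.} Take $T\in A$ with top eigenspace $\cV_0$. Write a
closed word of negative value as a product $X_l\cdots X_1$ of elementary
operators, and let $s(t)=(1+tX_l)\cdots(1+tX_1)$. Then $\chi$ is a
polynomial whose leading coefficient is the value of the word. So
$\chi(t)<0$ for large $t$.

\emph{Case $2\le d\le N/2$.} Let $\cV'=\bigoplus_{j\ge2}\cV_j$. Since
$k\ge2$, we have $\dim\cV'\ge n+1$, and so $\dim\cV'\ge N/2$. Let
$x,x^-,u\in U$ be pairwise non-proportional null future vectors. Let
$m\in L$ multiply $x$ by $2$ and $x^-$ by $1/2$, and fix
$\{x,x^-\}^\perp$ pointwise. We rescale $\tau(m)$ by positive scalars on
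$\cV_0$, on $\cV_1=U$ and on $\cV'$, so that:
\begin{itemize}
\item the eigenvalues on $\cV_0$ and on $\R x\subset\cV_1$ are greater
  than $1$;
\item the eigenvalues on $(x^-)^\perp\subset\cV_1$ are less than $1$;
\item the $(d-2)$th largest eigenvalue on $\cV'$, counted with
  multiplicity, equals $1$; or, if $d=2$, all eigenvalues on $\cV'$ are
  less than $1$.
\end{itemize}
A positive multiple $T$ of the resulting map lies in
$A\tau(L)\subset\overline{\cS}$. The top eigenspace of $\Lambda^dT$ is
the wedge of $\Lambda^2(\cV_0\oplus\R x)$ with the top eigenspace in
$\Lambda^{d-2}\cV'$.

Take $s(t)=(1+t\partial_u)(1+t\mu_u)$, using the elementary operators
between $\cV_0$ and $\cV_1$. This map preserves $\cV_0\oplus\cV_1$ and
is the identity on $\cV'$. So $\chi(t)$ is the determinant of its
compression to $\cV_0\oplus\R x$ along $(x^-)^\perp$. Let $\mathbf 1$
denote the generator $1$ of $\cV_0$. Since $u$ is null, $s(t)$ takes
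$\mathbf 1$ to $\mathbf 1+tu$, and it takes $x$ to $x+t\ip ux\mathbf 1$.
Hence
\[
  \chi(t)=1-t^2\,\frac{\ip ux\ip u{x^-}}{\ip x{x^-}},
\]
which is negative for large $t$.
\end{proof}

\subsection{Realizing chains of hyperplanes}

Identify $V$ with $\R^{n+1}$, equipped with the form
$\sqrt2\,v_0^2-v_1^2-\dots-v_n^2$, and let $e$ be the last basis vector.
The Galois conjugate of this form is definite. We recall some standard
consequences. The group $\Gamma_1=G\cap\SL(n+1,\Z[\sqrt2])$ is a
cocompact lattice. The subgroup $G_\Q=G\cap\SL(n+1,\Q(\sqrt2))$ is dense
in $G$ and commensurates $\Gamma_1$. For $g\in G_\Q$, the stabilizer in
$\Gamma_1$ of the hyperplane normal to $ge$ acts cocompactly on that
hyperplane.

The following congruence argument is of the kind used in \cite{Mil,JM}.

\begin{lem}\label{lem:cover}
Let $e_0\prec e_1\prec\dots\prec e_{r+1}$ be vectors in $G_\Q\,e$, normal
to hyperplanes $W_0,\dots,W_{r+1}$. There is a torsion-free subgroup
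$\Gamma<\Gamma_1$ of finite index such that the $W_i$ project to $r+2$
disjoint, embedded, co-oriented, closed hypersurfaces in
$\Gamma\backslash\HH^n$, and such that the only walls separating $W_0$
from $W_{r+1}$ are $W_1,\dots,W_r$.
\end{lem}

\begin{proof}
Let $p_i\in\Z[\sqrt2]^{n+1}$ be a positive integer multiple of $e_i$,
and let $\Gamma$ be the principal congruence subgroup of level
$\ell\ge3$. For $\gamma\in\Gamma$, the number
$\ip{\gamma p_i}{p_j}-\ip{p_i}{p_j}$ lies in $\ell\,\Z[\sqrt2]$. Its
Galois conjugate is bounded independently of $\gamma$ and $\ell$, by the
Cauchy--Schwarz inequality. Taking norms, we see that this number is
either zero or has absolute value at least a constant times $\ell^2$.

Let $D=d(W_0,W_{r+1})$. If $\ell$ is large, it follows that
$\ip{\gamma p_i}{p_j}=\ip{p_i}{p_j}$ whenever $d(\gamma W_i,W_j)\le D$.
When $i\ne j$, this equality says that $\gamma W_i$ and $W_j$ are at the
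positive distance $d(W_i,W_j)$. When $i=j$, it forces $\gamma p_i=p_i$,
because the conjugate form is definite. So the projections of the $W_i$
are disjoint, embedded and co-oriented.

Finally, a wall $\gamma W_i$ separating $W_0$ from $W_{r+1}$ meets their
common perpendicular, as does $W_i$. So $d(\gamma W_i,W_i)\le D$, and
$\gamma W_i=W_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}\,(2)]
Let $\mathfrak a$ be the Lie algebra of $A$. Since $\mathfrak{sl}(\cV)$
is simple, there are $s_1,\dots,s_l\in\SL(\cV)$ with
$\sum\Ad(s_i)\mathfrak a=\mathfrak{sl}(\cV)$. By
Proposition~\ref{prop:everything}, each of the elements
\[
  s_1,\quad s_1^{-1}s_2,\quad\dots,\quad s_{l-1}^{-1}s_l,\quad s_l^{-1}
\]
is a product of the form \eqref{eq:word}. Concatenate these products,
inserting $1\in A$ at each junction. We obtain $h_0,\dots,h_r\in G^+$
and a point of $A^r$ at which the map
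\[
  \Phi:A^r\to\SL(\cV),\qquad
  \Phi(a_1,\dots,a_r)=\tau(h_0)\,a_1\,\tau(h_1)\cdots a_r\,\tau(h_r)
\]
takes the value $1$. At this point $\Phi$ is a submersion, because
varying the inserted parameters produces the subspaces
$\Ad(s_i)\mathfrak a$. By the implicit function theorem, we can perturb
the $h_i$ into $G^+\cap G_\Q$ so that the image of $\Phi$ still contains
a neighborhood of $1$.

Let $e_0=e$ and $e_i=h_0\cdots h_{i-1}e$ for $1\le i\le r+1$, and let
$h=h_0\cdots h_r$. Then $e_0\prec\dots\prec e_{r+1}$. If $W_i$ is the
hyperplane normal to $e_i$, then $W_{r+1}=hW_0$ and
\[
  \Phi(a_1,\dots,a_r)=a_1[W_1]\cdots a_r[W_r]\,\tau(h).
\]
Take $\Gamma$ as in Lemma~\ref{lem:cover}, and let $\Omega_0$ be the
chamber between $W_0$ and $W_1$. Given $g\in L$ close to the identity,
choose $a_1,\dots,a_r$ with $\Phi(a_1,\dots,a_r)=\tau(g)$. Let $\rho_g$
be the bending with parameter $a_i$ along the image of $W_i$ for
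$1\le i\le r$, and with trivial parameter along the images of $W_0$ and
$W_{r+1}$. By \eqref{eq:chamber}, for $\gamma,\gamma'\in\Gamma$ we have
\begin{align*}
  \rho_g(\gamma)&=\tau(\gamma)&&\text{if }\gamma W_0=W_0,\\
  \rho_g(\gamma')&=\tau(gh^{-1}\gamma'hg^{-1})&&\text{if }\gamma'W_{r+1}=W_{r+1}.
\end{align*}
Let $\Theta$ be the stabilizer of $W_0$ in $\Gamma$, and let $\Theta'$
be the stabilizer of $W_{r+1}$. Since $h\in G_\Q$, the groups $\Theta$
and $h^{-1}\Theta'h$ are commensurable cocompact lattices in $L$.

First take $g=1$. Choose a nontrivial $\gamma'\in\Theta'$ such that
$\gamma=h^{-1}\gamma'h$ lies in $\Theta$. Then
$\rho_1(\gamma)=\rho_1(\gamma')$. But $\gamma\ne\gamma'$, since their
axes lie in the disjoint hyperplanes $W_0$ and $W_{r+1}$. So $\rho_1$ is
not injective.

Now take $g$ outside the commensurator of $\Theta$ in $L$, which is
countable. Then $\Theta$ and $gh^{-1}\Theta'hg^{-1}$ are incommensurable
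lattices in $L$, so they generate a non-discrete subgroup. Its image
under $\tau$ is contained in $\rho_g(\Gamma)$, and so $\rho_g(\Gamma)$
is not discrete.
\end{proof}

\end{document}
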